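\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{ex}[theo]{Example}
\theoremstyle{definition}
\newtheorem*{defin}{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Fitt}{Fitt}

\title{Legendrian embeddings of affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an algebraic Gromov--Lees theorem. A smooth complex affine
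variety $X$ of dimension $n$ is isomorphic to a closed Legendrian
subvariety of $\A^{2n+1}$ if and only if the algebraic symplectic bundle
$TX\oplus T^*X$ is trivial. For $n\le 3$ the only obstruction is the
class $c_1^2-2c_2$ in the Chow group.
\end{abstract}

\section{Introduction and statement of results}

This paper concerns subvarieties of affine space that are tangent to the
standard contact distribution. Varieties are complex and irreducible.
Maps, forms and bundles are algebraic unless we say otherwise.

\begin{defin}
Give $V=\C^{2m}$ the symplectic form $\omega=\sum dq_i\wedge dp_i$, and
give $\A^{2m+1}=V\times\C$ the contact form $\theta=dz-\sum p_i\,dq_i$.
Let $X$ be a smooth variety of dimension $n\ge1$.
An immersion $f\colon X\to\A^{2m+1}$ is \emph{isotropic} if
$f^*\theta=0$, and \emph{Legendrian} if in addition $m=n$.
A \emph{formal solution} is a bundle map $F\colon TX\to X\times V$ that
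embeds every tangent space as an isotropic subspace.
\end{defin}

If $f=(y,z)$ is an isotropic immersion, then $dy$ is a formal solution.
For real $C^\infty$ manifolds, the theorem of Gromov and Lees
\cite{Gro,Lee} gives the converse: every formal solution is homotopic to
one of this form. The usual proofs rely on cut-off functions, and much
less is known in the complex setting.

Bryant \cite{Bry} embedded every smooth projective curve in $\PP^3$ as a
Legendrian curve. For projective varieties of higher dimension there are
obstructions, found by Landsberg and Manivel \cite{LM}, and special
constructions \cite{LM,Buc}. Alarc\'on, Forstneri\v c and L\'opez
\cite{AFL} proved that every open Riemann surface has a proper holomorphic
Legendrian embedding in $\C^3$. In the last problem of their introduction
they ask whether a Stein manifold of dimension $n>1$ has such an embedding
in $\C^{2n+1}$.

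We solve the algebraic version of this problem. Call a symplectic matrix
over $\mathcal O(X)$ \emph{elementary} if it is a product of transvections
\[
 T_{u,c}(w)=w+c\,\omega(u,w)\,u,\qquad
 u\in\mathcal O(X)\otimes V,\quad c\in\mathcal O(X).
\]

\begin{theo}\label{main}
Let $X$ be a smooth affine variety and let $F_0\colon TX\to X\times\C^{2m}$
be a formal solution. Then there is a closed isotropic embedding
$f=(y,z)\colon X\to\A^{2m+1}$ such that $dy=gF_0$ for an elementary
matrix $g$.
\end{theo}

Scaling the coefficients $c$ joins $dy$ to $F_0$ by a polynomial family of
formal solutions. In Section~\ref{sec:imm} we construct an immersion with
the required differential. In Section~\ref{sec:emb} we turn it into a
closed embedding and deduce the following statements.

\begin{cor}\label{criterion}
For a smooth affine variety $X$ of dimension $n$, the following are
equivalent:
\begin{itemize}
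\item[(i)] $X$ has a closed Legendrian embedding in $\A^{2n+1}$;
\item[(ii)] $X$ has a Lagrangian immersion in $\A^{2n}$;
\item[(iii)] $TX\oplus T^*X$, with its natural form, is a trivial
symplectic bundle.
\end{itemize}
\end{cor}

\begin{ex}\label{examples}
Let $X$ be smooth and affine of dimension $n$.
\begin{itemize}
\item[(a)] If $X$ is an algebraic group, or a complete intersection in an
affine space, then it has a closed Legendrian embedding.
\item[(b)] If $n\le3$, then $X$ has a closed Legendrian embedding if and
only if $c_1(X)^2=2c_2(X)$ in $CH^2(X)$.
\item[(c)] Every $X$ has a closed isotropic embedding in $\A^{2m+1}$ with
$m=\lfloor 3n/2\rfloor$.
\item[(d)] The fourfold $SL_3/GL_2$ has no Legendrian immersion in $\A^9$,
not even a holomorphic one.
\end{itemize}
\end{ex}

In particular, the question of \cite{AFL} has a positive answer for every
affine manifold that satisfies (iii), and the embedding can be given by
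polynomials. We make no claim about Stein manifolds that are not
algebraic, or about formal solutions that are only holomorphic.

Homotopy principles often fail for regular maps, as L\'arusson and Truong
\cite{LT} showed for the basic Oka principle. The closest positive results
known to us concern curves, in particular the theorem of Alarc\'on and
L\'arusson \cite{AL} on regular directed immersions of affine curves.

The proof uses several known techniques. Making the components of a formal
solution exact one at a time is the method of removal of singularities of
Gromov and Eliashberg \cite[\S2.1]{Gro}. Lemma~\ref{linear} is of the same
kind as Gromov's algebraic solution of underdetermined linear systems
\cite[\S2.3.8]{Gro}. The adic Newton iteration and the jet argument of
Lemma~\ref{shear} go back to Tougeron \cite{Tou}. We also use symplectic
reduction along a hyperplane and the removal of double points by an
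incidence count, both of which Buczy\'nski \cite{Buc} applied to projective
Legendrian varieties.

The main difficulty is that a general map $X\to\A^n$ is not the projection
of a Lagrangian immersion near its points of corank two. We choose the
components of the projection successively, and after each choice we solve
the whole problem to infinite order along the critical locus. Adding one
component raises the corank by at most one. Hence points of corank two or
more only appear where a solution is already available.

\section{Isotropic immersions}\label{sec:imm}

\begin{prop}\label{immersion}
In the situation of Theorem~\ref{main} there is an isotropic immersion
$f=(y,z)$ such that $dy=gF_0$ with $g$ elementary, and such that
$(q_1,\dots,q_n)\circ f$ has finite fibres.
\end{prop}

\subsection{Construction}\label{sec:constr}

Put $A=\mathcal O(X)$ and $\Omega=\Omega^1_A$. We write $I_Z$ for the ideal
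of a closed set $Z$. An element $F\in\Omega\otimes V$ has components
$\alpha_i=q_i(F)$ and $\beta_i=p_i(F)$. It is a formal solution exactly when
these forms generate $\Omega$ and $\sum\alpha_i\wedge\beta_i=0$. To a formal
solution $F$ and a map $f=(y,z)$ we attach two \emph{errors},
\[
 \eps=dy-F,\qquad e=f^*\theta .
\]
Put $\varphi_F(u)=\omega(u,F)\in\Omega$ for $u\in A\otimes V$, and define
$\tau_F\colon\Omega\otimes V\to\Omega^2$ by
$\tau_F(\gamma\otimes u)=\gamma\wedge\varphi_F(u)$. Then
\begin{equation}\label{de}
 de=\tau_F(\eps)+\sum q_i(\eps)\wedge p_i(\eps).
\end{equation}

Let $U_k\subset A\otimes V$ be given by $q_1=\dots=q_k=0$. Let $G_k$ be the
group generated by the $T_{u,c}$ with $u\in U_k$. It preserves $U_k$ and
does not change $\alpha_1,\dots,\alpha_k$. For $u,u'\in U_k$ with
$\omega(u,u')=0$ it contains
\[
 E_{u,u'}=T_{u+u',1}T_{u,-1}T_{u',-1}\colon\quad
 w\mapsto w+\omega(u,w)u'+\omega(u',w)u .
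\]
We let $\Sym^2U_k$ act by $(uu')F=\varphi_F(u)u'+\varphi_F(u')u$. Squares
generate this module. So for an ideal $\fb$ and $\xi\in\fb\Sym^2U_k$, some
element of $G_k$ is congruent to $1+\xi$ modulo $\fb^2$. If $\xi$ involves
only mutually orthogonal vectors, then $1+\xi$ itself lies in $G_k$.

For any $F\in\Omega\otimes V$ put
\[
 M_k(F)=\varphi_F(U_k)
 =\langle\alpha_1,\dots,\alpha_m,\beta_{k+1},\dots,\beta_m\rangle .
\]
Omitting $\beta_{k+1}$ from this list gives $M_{k+1}(F)$. Let $M'_{k+1}(F)$
be the module obtained by omitting $\alpha_{k+1}$ instead.

\begin{lem}\label{move}
Any form in $\fb M'_{k+1}(F)$ can be added to $\alpha_{k+1}$ by an element
of $G_k$ congruent to $1$ modulo $\fb$. The same holds for $\fb M_{k+1}(F)$
and $\beta_{k+1}$.
\end{lem}

\begin{proof}
Write the form as $\varphi_F(cw+u)$, where $w=\partial_{q_{k+1}}$,
$c\in\fb$, $u\in\fb U_k$ and $q_{k+1}(u)=p_{k+1}(u)=0$. Apply
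$T_{w,c}E_{w,u}$. The second case is symmetric.
\end{proof}

Suppose now that $F$ is a formal solution with $\alpha_i=dx_i$ for $i\le k$.
Let $S$ be the critical locus of $x=(x_1,\dots,x_k)\colon X\to\A^k$. It is
the zero set of the \emph{Jacobian ideal}, generated by the determinants
$\Delta=\det(w_ix_j)$ for vector fields $w_1,\dots,w_k$. Put
$D=\sum_{i\le k}A\,dx_i$. Every vector field $w$ gives a relation
\begin{equation}\label{contract}
 \sum\alpha_i(w)\beta_i=\sum\beta_i(w)\alpha_i .
\end{equation}
By Cramer's rule, for each $i\le k$ there is a $w$ with
$w(x_j)=\Delta\delta_{ij}$. Therefore
\begin{equation}\label{jac}
 \Delta\,\Omega\subset M_k(F).
\end{equation}

We argue by induction on $k$ with the following hypothesis.
\begin{itemize}
\item[$(H_k)$] There are functions $x_1,\dots,x_k$ and a $G_k$-orbit
$\cF\subset G_0F_0$ whose elements have $\alpha_i=dx_i$ for $i\le k$. If
$k\ge1$, then $(x_1,\dots,x_{k-1})$ has finite fibres on $S$. Moreover there
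is $\hat f=(\hat y,\hat z)$, with components in the $I_S$-adic completion of
$A$, such that $q_i(\hat y)=x_i$ for $i\le k$, $\hat f^*\theta=0$, and
$d\hat y$ is a limit of elements of $\cF$.
\end{itemize}
Hypothesis $(H_0)$ holds because $S$ is then empty. In general, for $k<n$,
hypothesis $(H_k)$ implies that the nonempty fibres of $x$ have dimension
$n-k$.

\subsection{Correction of errors}

Let $I\subset A$ be an ideal. Call a submodule $M\subset\Omega$
\emph{$c$-solvable along $I$} if
\begin{equation}\label{solv}
 I^{a+c}\Omega\subset I^aM+d(I^a)+I^{a+c+1}\Omega
 \qquad\text{for all }a\ge1 .
\end{equation}
This property survives a change of the generators of $M$ by elements of
$I^{c+1}\Omega$. By iteration, the last exponent in \eqref{solv} can be made
arbitrarily large.

The \emph{multiplicity} of a tuple of functions $\pi$ at a point $s$ is the
colength of the ideal $(\pi_i-\pi_i(s))$ in $\widehat{\mathcal O}_{X,s}$.
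Having multiplicity at most $r$ is an open condition on the $r$-jet of
$\pi$, and it implies that this ideal contains $\mathfrak m_s^r$. If the
multiplicity is finite at each point of a closed set, then it is bounded
there, by the Noetherian property.

\begin{lem}\label{linear}
Let $M\subset\Omega$ be generated by $r$ forms and put $J=\Ann(\Omega/M)$.
Let $\pi$ consist of at most $r$ functions, each with $d\pi_i\in M$ or
$\pi_i\in J$. Let $Z$ be either $V(I)$ or $X$. Assume that
$I^r\subset\Fitt_1(\Omega/M)$ locally at each point of $Z$, and that $\pi$
has multiplicity at most $r$ at each point of $Z\cap V(J)$. Then there is a
$c$, depending only on $X$, $I$ and $r$, such that:
\begin{itemize}
\item[(a)] if $Z=V(I)$, then $M$ is $c$-solvable along $I$;
\item[(b)] if $Z=X$, then $I^{a+c}\Omega\subset I^aM+d(I^a)$ for all $a\ge1$.
\end{itemize}
In case (b) one may also take any $c$ for which $M$ is $c$-solvable.
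\end{lem}

\begin{proof}
Fix finite sets of generators of $\Omega$ and of $\bigwedge^nTX$. Let
$\beta$ and $\Theta$ belong to these sets, and let
$\gamma_1,\dots,\gamma_{n-1}$ be among the generators of $M$. Define a vector
field $v$ and a function $h$ by
\[
 \gamma(v)=\langle\gamma_1\wedge\dots\wedge\gamma_{n-1}\wedge\gamma,
 \Theta\rangle,\qquad h=\beta(v).
\]
These functions $h$ generate $\Fitt_1(\Omega/M)$, and their number is
bounded in terms of $X$ and $r$. For $\gamma\in M$ we have
$\gamma(v)\in\Fitt_0(\Omega/M)\subset J$. Cramer's rule gives
\begin{equation}\label{cramer}
 h\gamma\equiv\gamma(v)\beta\pmod M\qquad(\gamma\in\Omega).
\end{equation}

Put $\mathfrak k=\sum_{j=0}^rA\,v^j(J)$. We claim that
$h^\nu\in\mathfrak k$ locally at each point of $Z$, where $\nu\ge1$ depends
only on $n$ and $r$. This is clear outside $V(J)$. The ideal $\mathfrak k$
contains $v^j(\pi_i)$ for $1\le j\le r$. In \'etale coordinates these are
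universal polynomials in the $r$-jets of $\pi$ and $v$. Consider the open
set of jets where $\pi$ has multiplicity at most $r$. On this set their
common vanishing forces $v$ to vanish at the point, since otherwise $\pi$
would be constant to order $r$ on a smooth formal integral curve. The
Nullstellensatz on this open set proves the claim. Hence for every $N$ we
have a finite sum
\[
 h^\nu\equiv\sum_l a_l\,v^{j_l}(u_l)\pmod{I_Z^N},\qquad
 u_l\in J,\quad j_l\le r .
\]

Assume $h\ne0$. Let $b\in I^{a+r}$ and $\gamma\in\Omega$, and put
$g=bh^{r+2}\gamma(v)$. Multiply the last congruence by $g$ and integrate by
parts, using
\[
 g'v^j(u)=v\Bigl(\sum_{i<j}(-1)^iv^i(g')\,v^{j-1-i}(u)\Bigr)
 +(-1)^jv^j(g')\,u .
\]
We get $gh^\nu=v(H)+h^2\rho$ with $H\in h^2I^{a+1}$ and
$\rho\in I^aJ+I_Z^N$. Write $dH=h\gamma'$ with $\gamma'\in I^a\Omega$. Since
$A$ is a domain, $\gamma'(v)=gh^{\nu-1}-h\rho$. Applying \eqref{cramer}
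twice gives
\[
 bh^{\nu+r+2}\gamma\equiv gh^{\nu-1}\beta\equiv\gamma'(v)\beta\equiv dH
 \pmod{I^aM+I_Z^N\Omega}.
\]
Modulo $I_Z^N$, the functions $h^{\nu+r+2}$ generate an ideal containing a
power of $I$ whose exponent depends only on $X$ and $r$. This proves (a)
and (b), since $I_X=0$. For the last assertion, iterate \eqref{solv} until
the remainder is divisible enough for (b) to apply.
\end{proof}

The next lemma removes the error $e$.

\begin{lem}\label{newton}
Let $f=(y,z)$ be a map such that $M_{k+1}(dy)$ is $c$-solvable along $I$ and
$e\in I^{a+c}\Omega$, with $a\ge c+2$. Then over the $I$-adic completion
there is $\hat f\equiv f\pmod{I^a}$ with $\hat f^*\theta=0$ and with the
same components $q_1,\dots,q_{k+1}$ as $f$.
\end{lem}

\begin{proof}
For $u\in U_{k+1}$ and $H\in A$, replace $(y,z)$ by
$\bigl(y+u,\ z+H+\sum p_i(y)q_i(u)\bigr)$. Then $e$ becomes
\begin{equation}\label{var}
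 e+dH+\varphi_{dy}(u)-\sum p_i(u)\,dq_i(u).
\end{equation}
By \eqref{solv} we can choose $u\in I^aU_{k+1}$ and $H\in I^a$ so that this
lies in $I^{a+c+1}\Omega$. The form $dy$ is unchanged modulo $I^{c+1}$, so we
can repeat the step with $a+1$ in place of $a$ and pass to the limit.
\end{proof}

To remove $\eps$ we use the Artin--Rees lemma in the following form, with
the convention $I^\infty=0$.
\begin{itemize}
\item[(AR)] Let $C_2\to C_1\to C_0$ be a complex of finite modules over a
Noetherian ring, whose middle homology is killed by a power of $I$. There is
a $c$ such that, for $a+c\le N\le\infty$, an element of $I^{a+c}C_1$ with
image in $I^{N+c}C_0$ lies in the image of $I^aC_2$ modulo $I^NC_1$.
\end{itemize}
Indeed, Artin--Rees for the image of $C_1$ lets us correct the element to a
cycle. Then we apply Artin--Rees to the module of cycles.

In the next lemma $R$ is $A$ or an adic completion of $A$. Modules, groups
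and formal solutions are taken over $R$.

\begin{lem}\label{match}
Let $\cF$ be a $G_k$-orbit of formal solutions with $\alpha_i=dx_i$ for
$i\le k$. Let $I\subset A$ be an ideal with $V(I)\supset S$, and let
$\fa\supset\fa'$ be ideals of $R$. There is a $c$ with the following
property. Suppose that $F\in\cF$, that $a+c\le N\le\infty$, and that
\[
 \eps\in I^{a+c}\fa\,\Omega\otimes U_k,\qquad
 \tau_F(\eps)\in(I^{N+c}\fa+\fa')\,\Omega^2 .
\]
\begin{itemize}
\item[(a)] There is an $F'\in\cF$ with $F'\equiv F\pmod{I^a\fa}$ and
\[
 F'\equiv F+\eps\pmod{I^N\fa+\fa'+I^{2a}\fa^2}.
\]
\item[(b)] If $2m-n-k\ge2$ and $q_{k+1}(\eps)=0$, then $F'$ can be chosen
with the same component $\alpha_{k+1}$ as $F$.
\end{itemize}
\end{lem}

\begin{proof}
Let $K$ be the kernel of $\varphi_F\colon U_k\to\Omega$. Outside $S$ this map
is onto, by \eqref{jac}, so locally $U_k\cong\Omega\oplus K$ there. It
follows that the complex
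\[
 \Sym^2U_k\xrightarrow{\ \xi\mapsto\xi F\ }\Omega\otimes U_k
 \xrightarrow{\ \tau_F\ }\Omega^2
\]
is locally split exact outside $S$. Its isomorphism class does not depend on
$F\in\cF$, because $\varphi_{gF}(gu)=\varphi_F(u)$. Tensor it with $\fa/\fa'$
and apply (AR), with constant $c'$. For $c=2c'$ we obtain
$\xi\in I^{a+c'}\fa\Sym^2U_k$ with $\xi F\equiv\eps$ modulo
$I^{N+c'}\fa+\fa'$. This proves (a).

For (b) put $\fb=I^a\fa$ and $q=q_{k+1}$. Define
$\iota\colon\Sym^2U_k\to U_k$ by $\iota(uu')=q(u')u+q(u)u'$. This is a split
surjection with kernel $\Sym^2U_{k+1}$, and
$q(\xi F)=\varphi_F(\iota\xi)$. Let $K'\subset K$ be generated by the
elements
\begin{equation}\label{kappa}
 \omega(u,\kappa_1)\kappa_2-\omega(u,\kappa_2)\kappa_1,\qquad
 \kappa_1,\kappa_2\in K,\quad u\in U_k,\quad q(u)=1 .
\end{equation}
Outside $S$ the bundle $K$ has rank $2m-n-k\ge2$. There $\omega$ embeds it
fibrewise in $U_k^*$, since $\varphi_F$ is injective on the radical
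$\langle\partial_{p_1},\dots,\partial_{p_k}\rangle$ of $U_k$. The vectors $u$
in \eqref{kappa} generate $U_k$, so $K'=K$ outside $S$, and the isomorphism
class of the complex $K'\to U_k\to\Omega$ does not depend on $F$. We take
$c'$ large enough for this complex tensored with $\fa/\fa'$ as well, and
apply (AR) to $\iota\xi$. After changing $\xi$ modulo $I^N\fa+\fa'$, we have
$\xi\in\fb\Sym^2U_k$ and $\iota\xi\in\fb K'$.

Let $\kappa$ be an element \eqref{kappa} multiplied by an element of $\fb$.
Then $\omega(u,\kappa)=0$, and
\[
 T_{u,-q(\kappa)}E_{u,\kappa}F
 =F+\varphi_F(u)\bigl(\kappa-q(\kappa)u\bigr)=F+\xi_\kappa F,
 \qquad \xi_\kappa=u\kappa-\tfrac12q(\kappa)u^2 .
\]
This move preserves $\alpha_{k+1}$, and $\iota\xi_\kappa=\kappa$. Thus $\xi$
is a sum of elements $\xi_\kappa$ and an element of $\fb\Sym^2U_{k+1}$.
Perform the corresponding moves in turn, and finish with an element of
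$G_{k+1}$. When $F$ has already been replaced by $gF$, use
$g\kappa_1,g\kappa_2$ in \eqref{kappa}. Since $g\equiv1\pmod\fb$, the result
is $F+\xi F$ modulo $\fb^2$.
\end{proof}

\begin{cor}\label{closure}
For $\cF$ and $I$ as above there is an $N$ with the following property. Let
$F^*$ be a formal solution over the $I$-adic completion, with
$\alpha_i=dx_i$ for $i\le k$. If $F^*\equiv F\pmod{I^N}$ for some $F\in\cF$,
then $F^*$ is a limit of elements of $\cF$. If in addition $2m-n-k\ge2$ and
$F,F^*$ have the same $\alpha_{k+1}$, then these elements can be chosen with
that $\alpha_{k+1}$.
\end{cor}

\begin{proof}
The form $\tau_F(F^*-F)$ is quadratic in $F^*-F$. Apply Lemma~\ref{match},
with $\fa=R$ and $\fa'=0$, to a close approximation of $F^*-F$. For $a>c$ it
improves a congruence modulo $I^{a+c}$ to one modulo $I^{a+c+1}$.
\end{proof}

\subsection{General position}\label{sec:general}

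From now on we assume $(H_k)$ with $k<n$, and put $I=I_S$. Let $\pi^0$ be
the tuple $(q_1,\dots,q_m,p_{k+1},\dots,p_m)(\hat y)$. Obtain $\pi$ from it
by omitting $p_{k+1}$, and $\pi'$ by omitting $q_{k+1}$.

\begin{lem}\label{shear}
We can choose $\hat f$ in $(H_k)$ so that $\pi$ and $\pi'$ have finite
multiplicity at every point of $S$.
\end{lem}

\begin{proof}
First, $\pi^0$ has finite multiplicity at $s\in S$. Otherwise it is constant
on a nonconstant formal arc through $s$. This arc lies in a fibre of $x$,
hence not in $S$. By \eqref{jac} every $1$-form vanishes on it, which is
impossible.

Put $t=p_{k+1}$ and $\Psi=a_{k+1}(t)+\sum_{j>k+1}a_j(t)p_j$, where the $a_j$
are polynomials. The shear $q_j\mapsto q_j+\partial\Psi/\partial p_j$ lifts
to an automorphism of $\A^{2m+1}$ preserving $\theta$. Its differential along
any map $X\to V$ lies in $G_k$. So composing $\hat f$ with it preserves
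$(H_k)$.

Let $O'$ be the quotient of $\widehat{\mathcal O}_{X,s}$ in which $x$ and the
$p_j$ with $j>k+1$ are constant. Then $\dim O'\le m-k$. Put $t'=t-t(s)$.
After the shear, the multiplicity of $\pi$ at $s$ is the colength in $O'$ of
the ideal
\[
 \bigl(q_j-q_j(s)+P_j(t')\ :\ k<j\le m\bigr).
\]
Here $P=(P_j)$ is a tuple of polynomials without constant term. Its
$\ell$-jet depends linearly and surjectively on the $a_j$ of degree at most
$\ell+1$. Let $Y_\ell\subset S\times\C^{\ell(m-k)}$ be the closed set of
points $s$ and $\ell$-jets $P$ for which the colength exceeds $\ell$.
Truncation maps $Y_{\ell+1}$ into $Y_\ell$.

Every $\ell$-jet has an extension of finite colength. To see this, add
$\lambda_j(t')^{\ell+1}$ to $P_j$. Choose the constants $\lambda_j$ in turn,
so that each generator avoids the minimal primes of the previous ones that
do not contain $t'$. After $m-k$ steps every prime containing the ideal
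contains $t'$. It is then maximal, because $\pi^0$ has finite multiplicity.

The numbers $\dim Y_\ell-\ell(m-k)$ do not increase with $\ell$. Suppose they
stabilise at a finite value. From then on, each component of $Y_{\ell+1}$ of
top dimension is the full preimage of a component of $Y_\ell$. There are
finitely many components, so some jet has all its extensions in the sets
$Y_\ell$. This contradicts the previous paragraph. Hence
$\dim Y_\ell<\ell(m-k)$ for some $\ell$. The set of pairs $(s,(a_j))$ that
map to $Y_\ell$ then has smaller dimension than the space of the $(a_j)$.
So a general shear works for $\pi$ at all points of $S$.

Now repeat the argument with $q_j$ and $p_j$ interchanged for $j>k$. This
deals with $\pi'$, and it changes $\pi$ only by an automorphism of the
target.
\end{proof}

\begin{lem}\label{zeros}
Let $Y\subset X\setminus S$ be open and let $\gamma_0\in\Omega$. Let
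$L\subset\Omega$ be a submodule equal to $\Omega$ over $Y$. Then for some
$\gamma\in L$, the restriction of $\gamma_0+\gamma$ to each fibre of $x|_Y$
has finitely many zeros. The same holds if $\gamma_0$ is exact and $L=d\fb$
for an ideal $\fb$ with no zeros on $Y$.
\end{lem}

\begin{proof}
The $(k+1)$-tuples of distinct points of $Y$ lying in one fibre form a set
of dimension at most $k+(k+1)(n-k)$. By the Noetherian property, some
finite-dimensional subspace of $L$ realises, at every such tuple, all
$1$-jets of forms on the fibre. In the second case it realises all $1$-jets
of closed forms. Having a zero with singular derivative at each point of a
tuple is a condition of codimension $(k+1)(n-k+1)$. This exceeds the
dimension of the set of tuples. So a general $\gamma_0+\gamma$ has at most
$k$ such zeros in each fibre. In particular it has no curve of zeros in a
fibre.
\end{proof}

We now choose $x_{k+1}$. Take a large integer $N$. Call an object
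\emph{small} if it lies in $I^{N-b}$ times the relevant module, with $b$
independent of $N$. Choose $F\in\cF$ and $f=(y,z)$, with $q_i(y)=x_i$ for
$i\le k$, such that $F-d\hat y$ and $f-\hat f$ are small. Then both errors
are small.

The ideals $\Fitt_1$ of $\Omega/M_{k+1}(dy)$ and $\Omega/M'_{k+1}(dy)$
contain $\Fitt_0(\Omega/M_k(dy))$. By \eqref{jac} and Nakayama's lemma, the
latter contains a fixed power of $I$ near $S$. Lemmas~\ref{shear}
and~\ref{linear}(a) show that $M_{k+1}(dy)$ and $M'_{k+1}(dy)$ are
$c$-solvable along $I$, with $c$ independent of $N$. The same then holds
with $F$ in place of $dy$, and it remains true after small changes.

\emph{The form $\beta_{k+1}$.} Apply Lemma~\ref{zeros} to $\beta_{k+1}$ and
$L=I^NM_{k+1}(F)$, on the set where $L=\Omega$. At the other points outside
$S$, the modified form still lies outside the image of $M_{k+1}(F)$ in the
cotangent space. This image contains $dx_1,\dots,dx_k$, so the form does not
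vanish on the fibre there. By Lemma~\ref{move}, after a small change of $F$
in $\cF$, the form $\beta_{k+1}$ has finitely many zeros on each fibre of
$x|_{X\setminus S}$.

\emph{The form $\alpha_{k+1}$.} Put $M=M'_{k+1}(F)$ and $J=\Ann(\Omega/M)$.
By \eqref{contract} and \eqref{jac}, $J$ contains $\Delta\beta_{k+1}(w)$ for
every vector field $w$ that kills $x_1,\dots,x_k$. The common zero set of
these functions has finite fibres over $\A^k$. So finitely many of them,
together with $x$, satisfy the assumptions of Lemma~\ref{linear}(b). Apply
its last assertion to $\alpha_{k+1}-dq_{k+1}(y)$. We get a function $Q$ such
that $Q-q_{k+1}(y)$ is small and $dQ-\alpha_{k+1}$ is a small element of $M$.

These properties persist if we add to $Q$ an element of $I^{N+1}J^2$. By
Lemma~\ref{zeros} we can do this so that $Q$ has finitely many critical
points on each fibre outside $S\cup V(J)$. It has none on $V(J)\setminus S$,
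because there $dQ$ lies outside the image of $M$. Put $x_{k+1}=Q$. Make
$\alpha_{k+1}$ equal to $dx_{k+1}$ by Lemma~\ref{move}, and replace
$q_{k+1}(y)$ by $x_{k+1}$. Both changes are small.

Let $S^+\supset S$ be the critical locus of $(x_1,\dots,x_{k+1})$. By
construction $x$ has finite fibres on $S^+$. Let $\cF^+\subset\cF$ be the set
of elements with $\alpha_{k+1}=dx_{k+1}$.

\subsection{Extension along the critical locus}\label{sec:extend}

In this subsection we assume $2m-n-k\ge2$ and prove $(H_{k+1})$. The
assumption excludes only the case $m=n$, $k=n-1$.

Call a closed set $Z$ \emph{good} if there is a sequence of pairs $(F,f)$,
with $F\in\cF^+$ and $q_i(y)=x_i$ for $i\le k+1$, whose errors tend to zero
$I_Z$-adically. The set $S$ is good. To see this, apply Lemma~\ref{newton}
and then Corollary~\ref{closure} to the pair constructed above. This is
possible for large $N$, because the constants involved do not depend on $N$.

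Since $x$ has finite fibres on $S^+$, generic smoothness gives a finite chain
of closed sets from $S$ to $S^+$ whose consecutive terms satisfy the
assumption of the next lemma. So the lemma shows that $S^+$ is good.

\begin{lem}\label{extend}
Let $S\subset Z\subset W$ be closed sets. Assume that $W\setminus Z$ is
smooth and that $x$ restricts to an immersion on it. If $Z$ is good, then so
is $W$.
\end{lem}

\begin{proof}
Put $\fa=I_W$, and take a sequence showing that $Z$ is good. For each
$b\ge1$ we will arrange
\begin{equation}\label{order}
 \eps\equiv0\pmod{\fa^b},\qquad e\equiv0\pmod{\fa^{b+1}}
\end{equation}
for all but finitely many terms. This proves the lemma. All corrections will
tend to zero $I_Z$-adically along the sequence, so the errors will keep this
property. By Artin--Rees, a sequence in a submodule that tends to zero also
does so in the $I_Z$-adic topology of that submodule.

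\emph{The case $b=1$.} The module $\Omega/(\fa\Omega+A\,d\fa+D)$ is supported
on $Z$. So any sequence of forms tending to zero can eventually be written as
\begin{equation}\label{decomp}
 dH+\sum_{i\le k}b_i\,dx_i\pmod{\fa\Omega},\qquad H\in\fa,
\end{equation}
with $H$ and $b_i$ tending to zero. Apply this to the components of $\eps$.
After correcting $y$ we have $\eps\equiv\sum_{i\le k}dx_i\otimes u_i$ modulo
$\fa$, with $u_i\in U_{k+1}$. Apply the elements
$E_{\partial_{p_i},-u_i}\in G_{k+1}$ to $F$. Now only the components
$p_1,\dots,p_k$ of $\eps$ survive modulo $\fa$, and \eqref{de} becomes
\begin{equation}\label{de2}
 de\equiv\sum_{i\le k}dx_i\wedge p_i(\eps)\pmod{\fa}.
\end{equation}

Next we change only $z,p_1,\dots,p_k$, which preserves \eqref{de2}. Using
\eqref{decomp} we arrange $e\in\fa\Omega$. Consider the $A$-linear complex
\[
 \fa^2/\fa^3\oplus(\fa/\fa^2)^k\longrightarrow\fa\Omega/\fa^2\Omega
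 \xrightarrow{\ d\ }\Omega^2/(\fa\Omega^2+D\wedge\Omega),
\]
whose first map is $(H,b_i)\mapsto dH+\sum b_i\,dx_i$. At a point of
$W\setminus Z$, the tangent space $T$ to the fibre of $x$ embeds in the
normal space $T'$ of $W$. A bilinear form on $T'\times T$ that is symmetric
on $T\times T$ extends to a symmetric form on $T'$. So the complex is exact
outside $Z$. By \eqref{de2} the form $e$ is a cycle, and by (AR) we can
arrange $e\in\fa^2\Omega$.

The right side of \eqref{de2} now vanishes modulo $\fa$. Cartan's lemma
outside $S$, together with (AR), gives $p_i(\eps)\equiv\sum_jB_{ij}\,dx_j$
modulo $\fa$, with $B$ a symmetric $k\times k$ matrix. The substitution
$\beta_i\mapsto\beta_i+\sum_jB_{ij}\alpha_j$ belongs to $G_{k+1}$. It yields
\eqref{order} for $b=1$.

\emph{From $b$ to $b+1$.} Consider the $A$-linear map
\[
 \fa^{b+2}/\fa^{b+3}\ \oplus\ (\fa^{b+1}/\fa^{b+2})\otimes U_{k+1}
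 \longrightarrow(\fa^{b+1}/\fa^{b+2})\otimes\Omega
\]
given by $(H,u)\mapsto dH+\varphi_F(u)$. At a point of $W\setminus Z$, the
common kernel of the forms in $M_{k+1}(F)$ has dimension at most one, by
\eqref{jac}. A nonzero vector $v$ in it is tangent to the fibre of $x$, so it
is not tangent to $W$. Differentiation along $v$ maps the homogeneous
polynomials of degree $b+2$ on the normal space onto those of degree $b+1$.
So the map is onto outside $Z$.

Its cokernel is killed by a power of $I_Z$ that does not depend on $F$.
Indeed, the same argument applies over the $X$-scheme of finite type that
parametrises isotropic embeddings $T_sX\to V$ with $\alpha_i=dx_i$ for
$i\le k+1$. Each $F$ is a section of this scheme, and cokernels commute with
pull-back.

By \eqref{var} we can therefore arrange $e\in\fa^{b+2}\Omega$. The terms
neglected lie in $\fa^{2b+1}\Omega$, and $\eps$ still vanishes modulo
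$\fa^b$. Now \eqref{de} gives $\tau_F(\eps)\equiv0\pmod{\fa^{b+1}}$. Apply
Lemma~\ref{match}(b) with the ideals $I_Z$, $\fa^b$, $\fa^{b+1}$ and with
$N=\infty$. This makes $\eps$ vanish modulo $\fa^{b+1}$.
\end{proof}

It remains to pass from $\cF^+$ to a single $G_{k+1}$-orbit. By \eqref{jac}
for $k+1$, the modules $M_{k+1}(F)$ with $F\in\cF^+$ are all $c$-solvable
along $I_{S^+}$ for one $c$. Since $S^+$ is good, Lemma~\ref{newton} and
Corollary~\ref{closure} give a solution $\hat f$ over the $I_{S^+}$-adic
completion $R$, such that $d\hat y$ is a limit of elements $F_j\in\cF^+$.

Now apply the first part of Corollary~\ref{closure} over $R$, with $k+1$ in
place of $k$, to the orbit of $d\hat y$. For one large $j$ it gives
$g_l\in G_{k+1}$, defined over $R$, with $g_l\,d\hat y\to F_j$. Hence
$g_l^{-1}F_j\to d\hat y$. Transvections over $R$ are limits of transvections
over $A$. So the orbit $G_{k+1}F_j$ satisfies $(H_{k+1})$.

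\subsection{The last step}

\begin{proof}[Proof of Proposition~\ref{immersion}]
In both cases below we obtain functions $x_1,\dots,x_n$. The map they define
has finite fibres on its critical locus and is \'etale elsewhere, so it has
finite fibres. Let $\fd$ be its Jacobian ideal and put
$D^+=\sum_{i\le n}A\,dx_i$. Then $\fd\Omega\subset D^+$.

Suppose we have $F\in G_0F_0$ and $f$ with $q_i(y)=x_i$ for $i\le n$ and
$e=0$, such that $\eps$ has only components $p_1,\dots,p_n$. Then \eqref{de}
gives $p_i(\eps)=\sum_jB_{ij}\,dx_j$ for a symmetric matrix $B$ of rational
functions. If $B$ is regular, then $dy\in G_nF$ and we are done.

\emph{The case $m>n$.} The induction gives $(H_n)$. Choose $F$ and $f$ whose
errors vanish modulo $\fd^4$. Changing $p_1,\dots,p_n$ by elements of
$\fd^3$, we get $e=0$ and $\eps=\sum dx_i\otimes u_i$ with $u_i\in\fd U_n$.
The elements $E_{\partial_{p_i},-u_i}$ remove all components of $\eps$ except
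$p_1,\dots,p_n$, and these stay in $D^+$. So $B$ is regular.

\emph{The case $m=n$.} The induction gives $(H_k)$ for $k=n-1$. Take the pair
$(F,f)$ from Subsection~\ref{sec:general}. The module $M_n(F)=D^+$ is
$c$-solvable along $I=I_S$, and Lemma~\ref{linear}(b) applies to it with the
tuple $(x_1,\dots,x_n)$. So a small change of $p_n(y)$ gives
$p_n(\eps)\in D^+$. The error $e$ remains small.

Put $M=D+\fd^3\Omega$. The ideal $\Fitt_1(\Omega/M)$ contains the Jacobian
ideal of $(x_1,\dots,x_{n-1})$. For fixed generators $\Theta_l$ of
$\bigwedge^nTX$, consider the tuple formed by $x_1,\dots,x_{n-1}$ and the
functions
\[
 \langle dx_1\wedge\dots\wedge dx_n,\Theta_l\rangle^3\in\Ann(\Omega/M).
\]
It has finite multiplicity on $S^+$, which contains the support of
$\Omega/M$. On $S$ its multiplicity is bounded independently of $N$. For
this it is enough to check that the multiplicity is finite when $x_n$ is
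replaced by $q_n(\hat y)$. If it were not, there would be a nonconstant
formal arc in a fibre of $(x_1,\dots,x_{n-1})$ on which the Jacobian
vanishes. The arc is not contained in $S$, so $q_n(\hat y)$ would be constant
on it. This contradicts Lemma~\ref{shear}.

By both parts of Lemma~\ref{linear}, for large $N$ we have
$e\in dA+D+\fd^2D^+$. So we can make $e=0$ by changing
$z,p_1,\dots,p_{n-1}$ and adding an element of $\fd^2$ to $p_n$. Since
$d(\fd^2)\subset D^+$, we still have $p_n(\eps)\in D^+$. Thus the last row
and column of $B$ are regular. The other entries are then regular outside
$S$, where $dx_1,\dots,dx_{n-1}$ are independent. By $(H_{n-1})$ the set $S$
is empty or has codimension at least two. So $B$ is regular.
\end{proof}

\section{From immersions to embeddings}\label{sec:emb}

Let $f$ be as in Proposition~\ref{immersion}, and let
$x=(x_1,\dots,x_n)$ consist of its first $n$ components. The partial
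derivatives $\partial_i=\partial/\partial x_i$ act on the function field of
$X$. Consider the algebra
\[
 \cR=\{H\in A:\ \partial_iH\in A\text{ and }\partial_i\partial_jH\in A
 \text{ for all }i,j\}.
\]
For $H\in\cR$ let $f_H$ be obtained from $f$ by adding $H$ to $z$ and
$\partial_iH$ to $p_i$ for $i\le n$. Then $f_H^*\theta=0$. The differential
$dy$ is multiplied by the elementary matrix given by the Hessian of $H$. So
it is enough to find $H\in\cR$ such that $f_H$ is injective and proper.

\begin{lem}\label{flat}
There is a finite injective map $h\colon X\to\A^r$ whose components lie in
$\cR$ and include $x_1,\dots,x_n$.
\end{lem}

\begin{proof}
Let $\bar A\subset A$ be the integral closure of $P=\C[x_1,\dots,x_n]$ in the
function field. By Zariski's main theorem, $X$ is open in
$\operatorname{Spec}\bar A$. Define $\bar\cR\subset\bar A$ as above, with
$\bar A$ in place of $A$. It is a finite $P$-algebra.

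Choose $0\ne\delta\in P$ with $\delta\,\partial_i\bar A\subset\bar A$ for all
$i$. The first derivatives define a $P$-linear map
$\bar A\to(\delta^{-1}\bar A/\bar A)^n$. On its kernel the second derivatives
define another $P$-linear map, whose kernel is $\bar\cR$. These kernels
commute with completion at a maximal ideal of $P$. The derivations
$\delta\partial_i$ extend to the completion of $\bar A$ and kill its
idempotents, and $\delta$ is not a zero divisor there. So these idempotents
lie in the completion of $\bar\cR$. It follows that $\bar\cR$ separates the
points of $\operatorname{Spec}\bar A$.

Thus $\operatorname{Spec}\bar A\to\operatorname{Spec}\bar\cR$ is a finite
homeomorphism. The image $Y$ of $X$ is open, and $X\to Y$ is finite. By
Chevalley's theorem on finite images of affine schemes, $Y$ is affine. The
quotient rule gives $\mathcal O(Y)\subset\cR$. Take for $h$ a set of
generators of $\mathcal O(Y)$ that includes the $x_i$.
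\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The components of $f$ are integral over $\C[h]$. So they are
$O(|h|^{d-1})$ at infinity for some $d\ge2$. Let $H$ be a general polynomial
of degree at most $d$ in the components of $h$.

\emph{Injectivity.} The pairs $s\ne s'$ with $x(s)=x(s')$ form a set of
dimension at most $n$. For such a pair choose $l$ with $h_l(s)\ne h_l(s')$.
The functions $h_l$ and $h_l\cdot(x_i-x_i(s))$ show that the linear map
\[
 H\mapsto(H,\partial_1H,\dots,\partial_nH)(s)
 -(H,\partial_1H,\dots,\partial_nH)(s')
\]
is onto $\C^{n+1}$. So the equality $f_H(s)=f_H(s')$ imposes at least $n+1$
independent conditions on $H$. Hence the incidence set of triples
$(s,s',H)$ does not dominate the space of polynomials.

\emph{Properness.} Choose a smooth projective compactification of $X$ with
simple normal crossing boundary, on which $h$ and $x$ extend to morphisms to
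$\PP^r$ and $\PP^n$. Suppose that $f_H$ is bounded on a sequence converging to
a boundary point $s$. Then $x$ is regular at $s$. In local analytic
coordinates $H=\sigma/u^d$, where $\sigma$ is holomorphic and $u$ is a
monomial in the boundary coordinates, with $|u|^{-1}$ comparable to $|h|$.

By Bertini's theorem the divisor $\sigma=0$ is transverse to all boundary
strata. So either $\sigma(s)\ne0$, or $\partial\sigma/\partial t(s)\ne0$ for
a coordinate $t$ that does not occur in $u$. We have
$\partial H/\partial t=\sum\partial_iH\cdot\partial x_i/\partial t$, and the
factors $\partial x_i/\partial t$ are bounded. In both cases
$|H|+\sum|\partial_iH|$ is at least a positive multiple of $|h|^d$ near $s$.
Since $f=O(|h|^{d-1})$ and $|h|\to\infty$, this contradicts the boundedness
of $f_H$.

A proper injective immersion is a closed embedding.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{criterion}]
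Forgetting $z$ gives (i)$\Rightarrow$(ii). On an affine variety every
Lagrangian subbundle of a symplectic bundle has a Lagrangian complement. This
gives (ii)$\Rightarrow$(iii). A trivialisation as in (iii) restricts to a
formal solution on $TX$, so Theorem~\ref{main} gives (iii)$\Rightarrow$(i).
\end{proof}

\begin{proof}[Proof of Example~\ref{examples}]
We use Serre's theorem that a bundle of rank greater than $n$ on $X$ has a
nowhere vanishing section.

(a) In both cases $TX$ is trivial. For complete intersections this follows
from Suslin's theorem \cite{Sus} that a stably trivial bundle of rank $n$ on
a complex affine variety of dimension $n$ is trivial.

(b) We have $c_2(TX\oplus T^*X)=2c_2(X)-c_1(X)^2$, so the condition is
necessary. A nowhere vanishing section of a symplectic bundle on $X$ lies in
a trivial symplectic summand of rank two. So for $n\le3$ the bundle
$TX\oplus T^*X$ is the orthogonal sum of a trivial symplectic bundle and a
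symplectic bundle $E$ of rank two. If the condition holds, then
$c_1(E)=c_2(E)=0$. By Asok and Fasel \cite{AF}, bundles of rank two on a
smooth complex affine threefold are determined by their Chern classes in the
Chow groups. Applying this to $X\times\A^{3-n}$ shows that $E$ is trivial.
It is then trivial as a symplectic bundle too.

(c) Any embedding $X\subset\A^m$ gives a formal solution $F$ in $\C^{2m}$,
with all $\beta_i=0$. Suppose $2(m-n)>n$. Then $F(TX)^\perp/F(TX)$ has a
nowhere vanishing section. Lift it to a section $u$ of $F(TX)^\perp$. For
$2m\ge n+2$ the group $Sp_{2m}(A)$ is transitive on unimodular vectors
\cite{VS}, so we may assume that $u$ is constant. Then $F$ induces a formal
solution in $u^\perp/u\cong\C^{2m-2}$. Repeat this until $m\le3n/2$, and
apply Theorem~\ref{main}.

(d) This variety is an affine bundle over $\PP^2$ modelled on $T^*\PP^2$.
Therefore $c_2(TX\oplus T^*X)$ is $-6$ times the generator of
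$H^4(X,\mathbb Z)\cong\mathbb Z$. So there is not even a continuous formal
solution with $m=4$.
\end{proof}

\end{document}
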